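\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\bdy}{\partial}
\newcommand{\LC}{\overline{\nabla}}
\newcommand{\no}[1]{\lVert#1\rVert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\title[Propagation of analyticity across pseudoconvex hypersurfaces]
{On the propagation of analyticity across pseudoconvex hypersurfaces for nonlinear second order equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth solution of an analytic nonlinear second order equation which is analytic on one side of a pseudoconvex hypersurface is analytic across it. The theorem of Alinhac and M\'etivier (1984) requires every real bicharacteristic to be transversal to the hypersurface. Ours allows tangent ones, and so it applies to timelike hypersurfaces for quasilinear wave equations, and to ultrahyperbolic and mixed type equations. We obtain the same result, free of any choice of gauge, for Einstein metrics of arbitrary signature. The proof estimates an analytic Gevrey norm built on a vector field that depends on the solution. For this vector field the leading commutator has a sign, and it supplies the gain needed to close the estimate.
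\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$ be open, $n\geq2$. We study smooth real solutions of a fully nonlinear scalar equation
\begin{equation}\label{eq:F}
F(x,u,\bdy_xu,\bdy_x^2u)=0,
\end{equation}
and smooth $\R^m$-valued solutions of a system with scalar principal part
\begin{equation}\label{eq:sys}
g^{ij}(x,u,\bdy_xu)\,\bdy_i\bdy_ju=f(x,u,\bdy_xu).
\end{equation}
The functions $F$, $g^{ij}=g^{ji}$ and $f$ are real, and analytic near the values taken by their arguments. In the case of \eqref{eq:F}, $g^{ij}$ denotes the symmetric matrix $\bdy F/\bdy u_{ij}$. The principal symbol of the linearized operator is $p(x,\xi)=g^{ij}\xi_i\xi_j$, with $g^{ij}$ evaluated along $u$. No assumption is made on its rank or signature.

Suppose that $u$ is analytic on one side of a hypersurface. Is it analytic across the hypersurface? Three situations arise: there are no real bicharacteristics (the \emph{elliptic} case), all of them cross the hypersurface (the \emph{transversal} case), or some are tangent to it (the \emph{glancing} case). For a wave equation with $n\geq3$, the transversal case is that of spacelike hypersurfaces, and every timelike hypersurface is glancing. If $p$ has at least two positive and two negative directions, all hypersurfaces are glancing.

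In the elliptic case, smooth solutions are always analytic (cf. \cite{morrey}). For linear equations of real principal type, analytic singularities travel along bicharacteristics \cite{hor71,skk}. This settles the transversal case, and also the glancing case when the tangent rays bend into the region of analyticity, that is, when the hypersurface is \emph{pseudoconvex}. For nonlinear equations, Bony \cite{bony} proved the corresponding propagation theorem for Sobolev regularity.

Much less is known about analytic regularity for nonlinear equations. The linearized operator has merely smooth coefficients on the far side of the hypersurface, and analytic singularities interact, so the linear theory cannot be applied. Alinhac and M\'etivier \cite{am1,am2} solved the transversal case, for equations of any order. Further results on hyperbolic equations are in \cite{godin,gerard,kn,gt}, and first order equations are treated microlocally in \cite{ht}. More recently, Laurent and Loyola \cite{ll1} showed that for semilinear waves with nonlinearity $f(u)$, analyticity in time spreads from a region satisfying the geometric control condition. Their method is global and rests on a finite number of determining modes. They point out in \cite{ll1,ll2} that the local theory of \cite{am1,am2} does not seem to reach the timelike hypersurfaces arising in such problems. To our knowledge, no local theorem has been available in the glancing case.

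Here we prove such a theorem for \eqref{eq:F} and \eqref{eq:sys}, under the same pseudoconvexity condition as in the linear theory (Theorem \ref{thm:main}). We also prove it for Einstein metrics (Theorem \ref{thm:einstein}). These are known to be analytic when they are Riemannian \cite{dk} or, in vacuum, have a timelike Killing field \cite{mzh}, but they are not analytic in general. Equations of higher order, and systems whose principal part is not scalar, are not covered.

We use Gevrey norms, a technique that goes back to Foias and Temam \cite{ft}. We write them as sums of derivatives, as in \cite{kv}, with powers of a vanishing weight, as in \cite{kato}. The difficulty is that commuting $k$ derivatives through the equation costs a factor $k$, while a Carleman estimate gains only $k^{1/2}$ at glancing points. We therefore differentiate along the normal of a pseudoconvex foliation, taken with respect to the unknown metric $g^{ij}$. Tested against a multiplier of Morawetz type \cite{morawetz}, the leading commutator then becomes a positive term of size $k$ (Theorem \ref{thm:comm}). Since this normal depends on the solution, we are led to wave equations coupled to ordinary differential equations. Such systems were used for unique continuation for the Einstein equations by Alexakis \cite{alexakis} and by Ionescu and Klainerman \cite{ik}.

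Section \ref{sect:notation} fixes notation and Section \ref{sect:results} states the results. Section \ref{sect:prelim} collects properties of our norms, and Section \ref{sect:comm} contains the commutator estimate. We treat the coupled system in Section \ref{sect:apriori} and deduce the main theorems in Section \ref{sect:proofs}. Some elementary lemmas and an example are placed in the Appendix (Section \ref{sect:app}).

\section{Notation}\label{sect:notation}

\subsection{Pseudoconvexity and singular sets}
Smooth means $C^\infty$, and analytic means real analytic. Let $H_p=\bdy_\xi p\cdot\bdy_x-\bdy_xp\cdot\bdy_\xi$. A real $C^2$ function $\psi$ is \emph{pseudoconvex at $x_0$} if $d\psi(x_0)\neq0$ and, for all $\xi\in\R^n\setminus\{0\}$,
\begin{equation}\label{pc}
p(x_0,\xi)=H_p\psi(x_0,\xi)=0\quad\Longrightarrow\quad H_p^2\psi(x_0,\xi)>0
\end{equation}
(cf. \cite[Chapter 28]{hor85}). The transversal case is the one in which \eqref{pc} is vacuous. By compactness of the unit sphere, \eqref{pc} is stable under small changes of $x_0$ and of the $2$-jet of $\psi$. It does not depend on coordinates. It is also unchanged when $p$ is multiplied by a nonvanishing function of $x$, or $\psi-\psi(x_0)$ by a positive one.

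For a pseudo-Riemannian metric $g$ with Levi-Civita connection $\LC$, we take $p=g^{ij}\xi_i\xi_j$. Then \eqref{pc} says that $\LC^2\psi(v,v)>0$ for every nonzero null vector $v$ with $d\psi(v)=0$.

The \emph{singular set} $K$ of $u$ is the closed set of points near which $u$ is not analytic. A metric is \emph{analytic at $x$} if its components are analytic in some smooth chart around $x$, and its singular set $K$ is defined accordingly.

\subsection{Cylinders and partial analyticity}
Let $d=n-1$, $0<T\leq1$ and $\rho>0$. We set
\[
Q:=[0,T]\times\{y\in\R^d:|y|\leq2\rho\},\qquad Q_e:=\{(t,y)\in Q:\ t=T\text{ or }|y|\geq\rho\}.
\]
On $Q$ we write $D=\bdy_t$, $\nabla=\nabla_y$ and $\bdy=(D,\nabla)$. Functions on $Q$ are smooth in a neighborhood of $Q$, and $\no{\cdot}$ and $\no{\cdot}_\infty$ are the norms of $L^2(Q)$ and $L^\infty(Q)$. Norms of vectors and matrices are summed over the entries.

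A function is \emph{analytic in $t$} at a point if near that point it has the form $G(t,\sigma(y))$, with $G$ analytic and $\sigma$ smooth and vector valued. This class is closed under differentiation and under composition with analytic functions. It contains the solutions of analytic ordinary differential equations in $t$ whose initial data are smooth in $y$. By the Cauchy estimates, a function $f$ which is analytic in $t$ at every point of a compact set satisfies $|D^kf|\leq C^{k+1}k!$ there.

\subsection{Gevrey norms}
For $0<\eps\leq1$ and an integer $N\geq0$, define
\[
\no{f}_{N,\infty}:=\sum_{k=0}^N\frac{\eps^k}{k!}\no{t^kD^kf}_\infty,\qquad
\no{f}_{N,2}:=\sum_{k=0}^N\frac{\eps^k}{k!}\no{t^{k+1/2}D^kf},
\]
and $[f]_N:=\no{f}_{N,\infty}-\no{f}_\infty$. These quantities are finite for every smooth $f$. Constants never depend on $N$, $k$ or $\eps$.

\section{Main Results}\label{sect:results}

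\begin{thm}\label{thm:main}
Let $u\in C^\infty(\Omega)$ solve \eqref{eq:F} or \eqref{eq:sys}, and let $\psi$ be pseudoconvex at $x_0\in\Omega$. If $u$ is analytic in $\{x\in\Omega:\psi(x)>\psi(x_0)\}$, then $u$ is analytic in a neighborhood of $x_0$.
\end{thm}

\begin{thm}\label{thm:einstein}
Let $(\cM,g)$ be a smooth pseudo-Riemannian manifold with $\operatorname{Ric}=\Lambda g$ for a constant $\Lambda$, and let $\psi$ be pseudoconvex at $x_0$. If $g$ is analytic at every point of $\{\psi>\psi(x_0)\}$, then $g$ is analytic at $x_0$.
\end{thm}

The hypersurface in these theorems may be characteristic at $x_0$. The strict inequality in \eqref{pc} cannot be weakened to $\geq$, even for the flat wave equation (Section \ref{sect:example}).

\begin{cor}\label{cor}
Let $K$ be the singular set of a smooth solution of \eqref{eq:F} or \eqref{eq:sys}, or of a smooth Einstein metric.
\begin{enumerate}
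\item[(i)] If $\psi$ is pseudoconvex at every point, $a\in\R$, and $K\cap\{\psi\geq a\}$ is compact, then this set is empty.
\item[(ii)] Let $K$ be contained in a $C^2$ submanifold $S$ of positive codimension. Suppose that $\bdy_\xi p(x,\xi)\notin T_xS$ whenever $x\in S$, $\xi\neq0$ and $p(x,\xi)=0$. Then $K$ is empty.
\end{enumerate}
\end{cor}

For example, a smooth solution of a quasilinear wave equation, or a smooth vacuum spacetime, is analytic as soon as it is analytic off a timelike curve. A smooth solution of a nonlinear ultrahyperbolic equation has no isolated analytic singularities.

Both theorems will be reduced to a statement about a coupled system on $Q$. Let
\[
Pw:=D^2w+t\,b\cdot\nabla Dw+\nabla\cdot(h\nabla w),
\]
where $b$ is a smooth real vector and $h$ is a smooth real symmetric matrix. We assume that for some $0<\kappa\leq1$ and $\lambda\in\R$,
\begin{equation}\label{H}
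\lambda h-Dh\geq\kappa I,\qquad |D(tb)|\leq\kappa/6\quad\text{on }Q,\qquad|\lambda|T\leq1.
\end{equation}
The matrix $h$ itself may have any signature.

\begin{thm}\label{thm:coupled}
Let $Z$ and $U$ be smooth real vector valued functions on $Q$, with $t$ among the components of $Z$. Suppose that
\begin{equation}\label{coupled}
DZ=\Phi(Z,U),\qquad PU=f(Z,U,\bdy Z,\bdy U),\qquad b=b(Z,U),\qquad h=h(Z,U),
\end{equation}
where $\Phi,f,b,h$ are analytic near the values of their arguments. Suppose also that \eqref{H} holds, and that $Z,U$ are analytic in $t$ at every point of $Q_e$. Then there is a constant $C$ such that
\[
t^k|D^k(Z,U)|\leq C^{k+1}k!\quad\text{on }Q,\text{ for all }k\geq0.
\]
\end{thm}

The main tool is the following linear estimate. Given a smooth function $w$, put $w_k:=D^kw$, $\mathbf a:=(Dh,D^2h,D^2(tb))$, and
\begin{gather*}
E_k^2:=\no{t^kw_{k+1}}^2+\no{t^{k+1/2}\nabla w_k}^2,\qquad A_j:=\no{t^{j-1}D^{j-1}\mathbf a}_\infty\quad(j\geq1),\\
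B_k^2:=\int_{t=T}\big(|w_k|^2+|w_{k+1}|^2+|\nabla w_k|^2+|D^k(h\nabla w)|^2\big)\,dy.
\end{gather*}

\begin{thm}\label{thm:comm}
Assume \eqref{H}. There are $C$ and $k_0\geq1$ such that, for all $k\geq k_0$ and all real $w\in C^\infty(Q)$ vanishing near $|y|=2\rho$,
\[
E_k\leq C\,\Theta_k,\qquad
\Theta_k:=\frac1k\no{t^{k+1}D^kPw}+kE_{k-1}+\sum_{j=1}^k\binom kjA_jE_{k-j}+B_k.
\]
\end{thm}

No information is needed on the face $t=0$, and the term $k\,\nabla\cdot(Dh\,\nabla w_{k-1})$ of the commutator $[D^k,P]w$ causes no loss of derivatives.

\section{Preliminary estimates}\label{sect:prelim}

\begin{lem}\label{lem:norms}
For smooth $f,g$ on $Q$ and $N\geq0$,
\begin{enumerate}
\item[(i)] $\no{fg}_{N,2}\leq\no f_{N,\infty}\no g_{N,2}$,
\item[(ii)] $\no f_{N,2}\leq\no f+\eps\no{Df}_{N,2}$,
\item[(iii)] $[f]_{N+2}\leq\eps\no{Df}_\infty+C\eps^2\sum_{|\alpha|\leq d+3}\no{\bdy^\alpha f}_{N,2}$.
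\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the Leibniz rule. Part (ii) follows by shifting the index, since $t\leq1$. For (iii), let $k\geq2$. The function $t^kD^kf$ vanishes at $t=0$, and $H^d$ embeds in $L^\infty$ on a ball of $\R^d$. Hence
\[
\no{t^kD^kf}_\infty\leq C\sum_{|\beta|\leq d}\no{D(t^kD^k\nabla^\beta f)}\leq Ck\sum_{|\alpha|\leq d+3}\no{t^{k-2+1/2}D^{k-2}\bdy^\alpha f}.
\]
Multiply by $\eps^k/k!$, use $k/k!\leq1/(k-2)!$, and sum over $2\leq k\leq N+2$. The term $k=1$ is at most $\eps\no{Df}_\infty$.
\end{proof}

\begin{lem}\label{lem:comp}
Let $J\in C^\infty(Q;\R^l)$, and let $\Psi$ be analytic near $J(Q)$. There are $r_0,L>0$, independent of $N$ and $\eps$, such that $[J]_N\leq r_0$ implies $\no{\Psi(J)}_{N,\infty}\leq L$.
\end{lem}

\begin{proof}
By compactness, $|\bdy^\gamma\Psi|\leq C_0\,\gamma!\,(2r_0)^{-|\gamma|}$ on $J(Q)$ for some $C_0,r_0>0$. At each point of $Q$, the Fa\`a di Bruno formula is the identity of formal power series in $z$
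\[
\sum_{k\geq0}\frac{(zt)^k}{k!}D^k\big(\Psi(J)\big)=\sum_\gamma\frac{(\bdy^\gamma\Psi)(J)}{\gamma!}\Big(\sum_{k\geq1}\frac{(zt)^k}{k!}D^kJ\Big)^\gamma.
\]
The coefficients of $z^k$ with $k\leq N$ involve only $D^jJ$ with $j\leq N$. Bounding each of them on $Q$ and setting $z=\eps$, we get
\[
\no{\Psi(J)}_{N,\infty}\leq C_0\sum_\gamma(2r_0)^{-|\gamma|}[J]_N^{|\gamma|}\leq2^lC_0.\qedhere
\]
\end{proof}

\section{Commutator estimates}\label{sect:comm}
We now prove Theorem \ref{thm:comm}. Let $k\geq1$, and set
\[
\sigma:=k+\tfrac12,\qquad\mu(t):=\sigma t^{2k}(1+\lambda t),\qquad m_k:=t^{2k+1}w_{k+1}+\mu w_k.
\]
By \eqref{H}, $|\mu|\leq2\sigma t^{2k}$ and $|\mu'|\leq Ck^2t^{2k-1}$. We compute $\int_Q(D^kPw)\,m_k$ by treating the three terms of $P$ separately.

Call a quantity \emph{admissible} if it is bounded by $Ck\,\Theta_k(E_k+\Theta_k)$, and write $\equiv$ for equality modulo admissible quantities. Integration by parts in $y$ produces no boundary terms, and the terms at $t=0$ vanish because of the weights. Every term at $t=T$ that appears below is bounded by $CkB_k^2$, and so is admissible.

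Since $\no{t^{k-1}w_k}\leq E_{k-1}$, any function $G$ satisfies
\begin{equation}\label{pair}
\Big|\int Gm_k\Big|\leq\no{t^{k+1}G}\,(E_k+2\sigma E_{k-1}).
\end{equation}
In particular,
\begin{equation}\label{source}
\int(D^kPw)\,m_k\equiv0.
\end{equation}
We abbreviate $\Sigma_k:=\sum_{j=1}^k\binom kjA_jE_{k-j}$.

\subsection{The normal term}
Integrating by parts in $t$ gives
\[
\int w_{k+2}m_k\equiv-\int(\sigma t^{2k}+\mu)|w_{k+1}|^2-\int\mu'w_kw_{k+1}.
\]
The last integral is bounded by $Ck^2E_{k-1}E_k$, which is admissible. Thus
\begin{equation}\label{normal}
\int w_{k+2}m_k\equiv-\sigma\int t^{2k}(2+\lambda t)|w_{k+1}|^2.
\end{equation}

\subsection{The tangential term}
Let $G_k:=D^k(h\nabla w)$. We integrate by parts in $y$, and then move one $t$-derivative from $\nabla w_{k+1}$:
\begin{align}
\int(\nabla\cdot G_k)\,m_k&=-\int t^{2k+1}G_k\cdot\nabla w_{k+1}-\int\mu\,G_k\cdot\nabla w_k\notag\\
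&\equiv\int t^{2k+1}G_{k+1}\cdot\nabla w_k+\sigma\int t^{2k}(1-\lambda t)\,G_k\cdot\nabla w_k.\label{tan1}
\end{align}
By the Leibniz rule,
\[
G_{k+1}=h\nabla w_{k+1}+(k+1)Dh\,\nabla w_k+S_k,\qquad G_k=h\nabla w_k+S_k',
\]
where
\[
S_k=\sum_{j=1}^k\binom{k+1}{j+1}D^{j+1}h\,\nabla w_{k-j},\qquad S_k'=\sum_{j=1}^k\binom kjD^jh\,\nabla w_{k-j}.
\]
We have $t^j|D^{j+1}h|\leq A_j$ and $t^{j-1}|D^jh|\leq A_j$, while $\binom{k+1}{j+1}\leq(k+1)\binom kj$. Therefore
\[
\no{t^{k+1/2}S_k}\leq(k+1)\Sigma_k,\qquad\no{t^{k-1/2}S_k'}\leq\Sigma_k.
\]
So $S_k$ and $S_k'$ contribute at most $Ck\Sigma_kE_k$ to \eqref{tan1}, which is admissible. Since $h$ is symmetric,
\[
\int t^{2k+1}h\nabla w_{k+1}\cdot\nabla w_k\equiv-\sigma\int t^{2k}h\nabla w_k\cdot\nabla w_k-\frac12\int t^{2k+1}Dh\,\nabla w_k\cdot\nabla w_k.
\]
When this is inserted in \eqref{tan1}, the terms with $\sigma t^{2k}h$ cancel, and the coefficient of $t^{2k+1}Dh$ is $k+1-\frac12=\sigma$. Hence
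\begin{equation}\label{tangential}
\int(\nabla\cdot G_k)\,m_k\equiv-\sigma\int t^{2k+1}(\lambda h-Dh)\nabla w_k\cdot\nabla w_k.
\end{equation}

\subsection{The mixed term}
Write
\[
D^k(tb\cdot\nabla Dw)=tb\cdot\nabla w_{k+1}+kD(tb)\cdot\nabla w_k+S_k'',
\]
where $S_k''=\sum_{j=1}^{k-1}\binom k{j+1}D^{j+1}(tb)\cdot\nabla w_{k-j}$. As above, $\no{t^{k+1}S_k''}\leq k\Sigma_k$. By \eqref{pair}, the contribution of $S_k''$ is admissible. By \eqref{pair} and \eqref{H}, the second term contributes at most $\frac16\sigma\kappa E_k^2+Ck^2E_kE_{k-1}$.

For the first term, integration by parts in $y$ gives
\[
\int(tb\cdot\nabla w_{k+1})\,m_k=-\frac12\int t^{2k+2}(\nabla\cdot b)|w_{k+1}|^2-\int t\mu\,w_{k+1}\big(b\cdot\nabla w_k+(\nabla\cdot b)w_k\big).
\]
Integrating the bound on $D(tb)$ from $t=0$ shows that $|b|\leq\kappa/6$. The right side is therefore bounded by $(C+\frac13\sigma\kappa)E_k^2+CkE_kE_{k-1}$. Altogether,
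\begin{equation}\label{mixed}
\Big|\int D^k(tb\cdot\nabla Dw)\,m_k\Big|\leq\big(C+\tfrac12\sigma\kappa\big)E_k^2+Ck\,\Theta_k(E_k+\Theta_k).
\end{equation}

\subsection{Conclusion}
By \eqref{H}, the right sides of \eqref{normal} and \eqref{tangential} add up to at most $-\sigma\kappa E_k^2$. Combining this with \eqref{source} and \eqref{mixed}, we obtain
\[
\sigma\kappa E_k^2\leq\big(C+\tfrac12\sigma\kappa\big)E_k^2+Ck\,\Theta_k(E_k+\Theta_k).
\]
For $k\geq k_0$ we have $C\leq\sigma\kappa/4$. Then $E_k^2\leq C\Theta_k(E_k+\Theta_k)$, which proves Theorem \ref{thm:comm}.\qed

\section{Proof of Theorem \ref{thm:coupled}}\label{sect:apriori}

\subsection{Part I: The prolonged system}
Let $\ell:=d+3$, and define
\begin{gather*}
J:=(\bdy^\alpha Z,\bdy^\alpha U)_{|\alpha|\leq\ell},\qquad V:=(\bdy^\alpha Z)_{|\alpha|\leq2\ell},\\
W:=(\bdy^\alpha U)_{|\alpha|\leq2\ell-1},\qquad\Xi:=(1,V,W,\bdy W).
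\end{gather*}
Thus $\Xi$ contains all derivatives of $Z$ and $U$ of order at most $2\ell$. We claim that
\begin{equation}\label{prolonged}
D(V,W)=\cA_1(J)\,\Xi,\qquad PW=\cA_2(J)\,\Xi,
\end{equation}
with matrices $\cA_1,\cA_2$ that are analytic near $J(Q)$.

Indeed, the entries of $DW$ are entries of $\Xi$. The entries of $DV$ are the functions $\bdy^\alpha\Phi$ with $|\alpha|\leq2\ell$. Those of $PW$ are the functions $\bdy^\alpha f+[P,\bdy^\alpha]U$ with $|\alpha|\leq2\ell-1$. Each of these is a sum of terms consisting of an analytic function of $(Z,U,\bdy Z,\bdy U)$ times a product of derivatives of $Z$ and $U$, of orders $1\leq o_i\leq2\ell$. In $\bdy^\alpha\Phi$ and $[P,\bdy^\alpha]U$ we have $\sum o_i\leq2\ell+1$. In $\bdy^\alpha f$ we have $\sum(o_i-1)\leq2\ell-1$. In either case at most one $o_i$ exceeds $\ell$, and \eqref{prolonged} follows.

The vector $\mathbf a$ is also an analytic function of $J$. By Lemma \ref{lem:comp}, there are $r_0,L>0$ such that
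\begin{equation}\label{boot}
[J]_N\leq r_0
\end{equation}
implies
\begin{equation}\label{coeff}
\no{\cA_1(J)}_{N,\infty}+\no{\cA_2(J)}_{N,\infty}+\no{\mathbf a}_{N,\infty}\leq L.
\end{equation}

Fix a smooth function $0\leq\chi(y)\leq1$ which equals $1$ for $|y|\leq\rho$ and vanishes near $|y|=2\rho$. Put $w:=\chi W$. Let $E_k$ and $B_k$ be the sums, over the components of $w$, of the quantities in Theorem \ref{thm:comm}. The functions $\bdy((1-\chi)W)$ and $[P,\chi]W$ are supported in $Q_e$. Like $w$ and $h\nabla w$, they are analytic in $t$ at each point of $Q_e$. Hence there is $\eps_0>0$ such that, for $\eps\leq\eps_0$ and all $N$,
\begin{equation}\label{ext}
\no{\bdy((1-\chi)W)}_{N,2}+\no{[P,\chi]W}_{N,2}+\sum_{k\geq0}\frac{\eps^k}{k!}B_k\leq C.
\end{equation}

\subsection{Part II: A priori bounds}
Let $\eps\leq\eps_0$, and suppose that \eqref{boot} holds for some $N$. Set
\[
X_N:=\no\Xi_{N,2},\qquad\cE_N:=\sum_{k=0}^N\frac{\eps^k}{k!}E_k.
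\]
Lemma \ref{lem:norms}(i),(ii), together with \eqref{prolonged} and \eqref{coeff}, gives $\no{(V,W)}_{N,2}\leq C+\eps LX_N$. By \eqref{ext}, $\no{\bdy W}_{N,2}\leq C\cE_N+C$. If $\eps L\leq1/2$, it follows that
\begin{equation}\label{XN}
X_N\leq C_1(1+\cE_N).
\end{equation}

Next let $k_1\geq k_0$. We multiply the inequality of Theorem \ref{thm:comm} by $\eps^k/k!$ and sum over $k_1\leq k\leq N$. Since $Pw=\chi\cA_2(J)\Xi+[P,\chi]W$,
\[
\sum_{k=k_1}^N\frac{\eps^k}{k!}\,\frac1k\no{t^{k+1}D^kPw}\leq\frac{1}{k_1}\no{Pw}_{N,2}\leq\frac{LX_N+C}{k_1}.
\]
The next two terms of $\Theta_k$ satisfy
\[
\sum_{k=1}^N\frac{\eps^k}{k!}\,kE_{k-1}\leq\eps\cE_N,\qquad
\sum_{k=1}^N\frac{\eps^k}{k!}\sum_{j=1}^k\binom kjA_jE_{k-j}\leq\cE_N\sum_{j=1}^N\frac{\eps^j}{j!}A_j\leq\eps L\cE_N.
\]
The last term is controlled by \eqref{ext}. Using \eqref{XN}, we arrive at
\[
\cE_N\leq\sum_{k<k_1}E_k+C_2+C_2\Big(\frac1{k_1}+\eps\Big)\cE_N,
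\]
where $C_2$ is independent of $N$, $\eps$ and $k_1$. Fix $k_1\geq\max\{k_0,4C_2\}$, and require $\eps\leq1/(4C_2)$. Since $\cE_N$ is finite, the last term can be absorbed. By \eqref{XN}, we conclude that $X_N\leq M$, with $M$ independent of $N$ and $\eps$.

Because $\ell+d+3=2\ell$, the entries of $\bdy^\alpha J$ with $|\alpha|\leq d+3$ are entries of $\Xi$. Lemma \ref{lem:norms}(iii) now gives
\[
[J]_{N+2}\leq\eps\no{DJ}_\infty+C\eps^2M.
\]
Finally, fix $\eps$ so small that the earlier restrictions hold and the right side is at most $r_0$. Then \eqref{boot} for $N$ implies \eqref{boot} for $N+2$. Since $[J]_0=0$, \eqref{boot} holds for all $N$. Thus $t^k|D^kJ|\leq r_0\eps^{-k}k!$ for every $k\geq1$.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:einstein}}\label{sect:proofs}

\subsection{Part I: Choice of the cylinder}
In both theorems we argue by contradiction and suppose that $x_0\in K$. By Lemma \ref{lem:touch}, applied in a chart, there are a point of $K$, which we take as the origin, a quadratic polynomial $\phi$, and $\delta>0$ such that
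\begin{equation}\label{touch}
\begin{gathered}
\phi(0)=0,\qquad p(0,d\phi(0))\neq0,\qquad\phi\text{ is pseudoconvex at }0,\\
\phi\leq-\delta|x|^2\ \text{ on }K\text{ near }0.
\end{gathered}
\end{equation}
We will show that $0\notin K$.

\begin{lem}\label{lem:box}
Let $(s,y)$ be smooth coordinates centered at $0$, with dual variables $(\tau,\eta)$. Suppose that $s$ is a smooth positive multiple of $\phi$, and that $p$ is a nonvanishing function of $(s,y)$ times $\tau^2+h(s,y)\eta\cdot\eta$. Then there are $\kappa\in(0,1]$, $\lambda\in\R$ and $\rho,\theta>0$ such that, with $t:=s+\theta$ and $T:=2\theta$,
\[
T\leq1,\qquad|\lambda|T\leq1,\qquad\lambda h-Dh\geq2\kappa I\ \text{ on }Q,\qquad K\cap Q_e=\emptyset.
\]
\end{lem}

\begin{proof}
We may assume that $p=\tau^2+h\eta\cdot\eta$. Then $H_ps=2\tau$ and $H_p^2s=-2\,\bdy_sh\,\eta\cdot\eta$. Pseudoconvexity therefore says that, at the origin, $-\bdy_sh\,\eta\cdot\eta>0$ whenever $\eta\neq0$ and $h\eta\cdot\eta=0$.

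Finsler's lemma \cite{finsler} states that a real quadratic form which is positive on the nonzero zeros of a second form becomes positive definite after a suitable real multiple of the second is added. Hence $\lambda h-\bdy_sh>0$ at the origin for some $\lambda$. Choose $\kappa$ and $\rho$ so that $\lambda h-\bdy_sh\geq2\kappa I$ for $|s|\leq\rho$, $|y|\leq2\rho$. By \eqref{touch} we may also assume that points of $K$ in this set satisfy $s\leq-\delta'|y|^2$, for some $\delta'>0$. It suffices to take $\theta<\min\{\rho,\delta'\rho^2\}$ so small that $2\theta\leq1$ and $2\theta|\lambda|\leq1$.
\end{proof}

\subsection{Part II: Proof of Theorem \ref{thm:main}}
Make an analytic change of variables so that $x=(s,z)\in\R\times\R^d$ with $s=\phi$. This preserves the form of \eqref{eq:F} and \eqref{eq:sys}. Let $v:=(\bdy_x^\alpha u)_{|\alpha|\leq3}$. Differentiating the equation up to three times, and dividing by $g^{00}=p(x,ds)\neq0$, we obtain a system
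\begin{equation}\label{vsys}
g^{ij}(x,v)\,\bdy_i\bdy_jv=\tilde f(x,v,\bdy_xv),\qquad g^{00}=1,
\end{equation}
with analytic $g^{ij}$ and $\tilde f$. (For the component $u$ itself, the left side is already a function of $(x,v)$.) Let $\gamma(x):=\big(g^{0i}(x,v(x))\big)_{1\leq i\leq d}$. The coefficients $g^{ij}$ involve at most two derivatives of $u$. Hence $\gamma$ and its first derivatives are analytic functions of $(x,v)$.

Define smooth coordinates $(s,y)$ by $z=\zeta(s,y)$, where $\bdy_s\zeta=\gamma(s,\zeta)$ and $\zeta(0,y)=y$. By \eqref{cross} below with $c=0$, these coordinates satisfy the hypotheses of Lemma \ref{lem:box}. Fix $\kappa,\lambda,\rho,\theta$ as in that lemma. For small $c\in\R^d$, let
\[
X_c(t,y):=(t-\theta,\zeta_c(t,y)),\qquad D\zeta_c=\gamma(X_c)+tc,\qquad\zeta_c(\theta,y)=y.
\]
The map $X_c$ sends $D$ to the vector field
\[
D_c:=\bdy_s+\big(\gamma+(s+\theta)c\big)\cdot\bdy_z.
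\]
Put $\mathsf M:=\nabla\zeta_c$, $Z:=(t,\zeta_c,\mathsf M)$ and $U:=v\circ X_c$. Since $D\mathsf M=(\bdy_z\gamma)(X_c)\,\mathsf M$, the first equation of \eqref{coupled} holds.

The Jacobian matrix of $X_c$ is an analytic function of $(Z,U)$. So in the variables $(t,y)$, the second order coefficients of \eqref{vsys} are analytic functions of $(Z,U)$, and the remaining terms are analytic functions of $(Z,U,\bdy Z,\bdy U)$. From $dy=\mathsf M^{-1}(dz-(\gamma+tc)\,ds)$ we compute the inner products of covectors
\begin{equation}\label{cross}
g(dt,dt)=1,\qquad g(dt,dy)=-t\,\mathsf M^{-1}c.
\end{equation}
Thus the second equation of \eqref{coupled} holds, with $b=-2\mathsf M^{-1}c$.

As $c\to0$, $X_c$ converges to $X_0$ with all derivatives. Hence there are $c_0>0$ and a ball $B_0$ centered at $0$ such that, for $|c|<c_0$,
\begin{equation}\label{persist}
\eqref{H}\text{ holds},\qquad X_c(Q_e)\cap K=\emptyset,\qquad B_0\subset X_c\big(Q\cap\{t\geq\theta/2\}\big).
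\end{equation}
Near $X_c(Q_e)$ the functions $v$ and $\gamma$ are analytic, so $\zeta_c$ solves an analytic ordinary differential equation there. It follows that $Z$ and $U$ are analytic in $t$ at each point of $Q_e$. Theorem \ref{thm:coupled} now gives
\[
|D_c^k(x,v)|\leq C_c^{k+1}k!\quad\text{on }B_0,\qquad k\geq0,\quad|c|<c_0.
\]

For $a=(a_0,a')\in\R\times\R^d$, let $Y_a:=a_0(\bdy_s+\gamma\cdot\bdy_z)+(s+\theta)\,a'\cdot\bdy_z$. The map $a\mapsto Y_a(0)$ is a linear isomorphism, and $Y_a=a_0D_{a'/a_0}$ on the open cone $|a'|<c_0a_0$. By Lemma \ref{lem:fields}, $v$ is analytic near $0$. This contradicts $0\in K$.\qed

\subsection{Part III: Proof of Theorem \ref{thm:einstein}}
Replacing $g$ by $-g$ if necessary, assume that $p(0,d\phi(0))>0$. For small $c\in\R^n$, the hypersurface $S_c:=\{\phi+c\cdot x=0\}$ passes through $0$. Parametrize it by $\iota_c(y)$, smoothly in $(c,y)$, with $\iota_c(0)=0$. Let $\nu_c$ be its unit normal, pointing to the side where $\phi+c\cdot x>0$.

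In the Gaussian coordinates $(s,y)\mapsto\exp_{\iota_c(y)}(s\nu_c)$, the symbol has the form $p=\tau^2+h\eta\cdot\eta$. Apply Lemma \ref{lem:box} with $c=0$, and put
\[
X_c(t,y):=\exp_{\iota_c(y)}\big((t-\theta)\nu_c\big).
\]
As before, \eqref{persist} holds for $|c|<c_0$, now with $b=0$.

Complete $\nu_c$ to a smooth orthonormal frame along $S_c$, and extend it by parallel transport along the normal geodesics. This gives a frame $e_0=D,e_1,\dots,e_d$. In the coordinates $(t,y)$, write
\[
e_A=e_A^\mu\bdy_\mu,\qquad\LC_{e_A}e_B=\omega_{AB}^Ce_C,\qquad R(e_A,e_B)e_C=R_{ABC}{}^Ee_E,
\]
where $R(X,Y)=[\LC_X,\LC_Y]-\LC_{[X,Y]}$. Since $\LC_{e_0}e_A=0$, we have $[e_0,e_A]=-\omega_{A0}^Be_B$. Consequently
\[
De_A^\mu=-\omega_{A0}^Be_B^\mu,\qquad D\omega_{AB}^C=R_{0AB}{}^C-\omega_{A0}^E\,\omega_{EB}^C.
\]
This is the first equation of \eqref{coupled}, for $Z:=(t,e_A^\mu,\omega_{AB}^C)$ and $U:=(R_{ABC}{}^E)$.

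The Ricci tensor is parallel, so the contracted Bianchi identity shows that $R$ is divergence free. Taking the divergence of the second Bianchi identity then gives the usual equation $\LC^A\LC_AR=R*R$, whose right side is a sum of contractions of $R\otimes R$. In the frame, it says that $g^{\mu\nu}\bdy_\mu\bdy_\nu U$ is a polynomial in $(Z,U,\bdy Z,\bdy U)$. Moreover, $g^{\mu\nu}=\sum_A\pm e_A^\mu e_A^\nu$ is a polynomial in $Z$. Hence the second equation of \eqref{coupled} holds.

Near a point of $X_c(Q_e)$, choose a chart in which $g$ is analytic. In this chart, $X_c$ and the frame solve the geodesic and parallel transport equations. These are analytic equations, and the data are smooth in $y$. So $X_c$ and the frame are analytic in $t$. The same is true of $Z$ and $U$, which are obtained from them by differentiation and analytic operations. Thus Theorem \ref{thm:coupled} applies.

For a tangent vector $v$, write $\LC_v^kR:=(\LC^kR)(v,\dots,v;\,\cdot\,)$, and measure tensors in a fixed chart. Let $N_c$ be the image of $D$ under $X_c$. The frame is parallel along the geodesic field $N_c$, so $D^kU$ consists of the frame components of $\LC_{N_c}^kR$. We conclude that
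\begin{equation}\label{curv}
|\LC_{N_c}^kR|\leq C_c^{k+1}k!\quad\text{on }B_0,\qquad k\geq0,\quad|c|<c_0.
\end{equation}
For each $M$, the set of $c$ for which \eqref{curv} holds with $C_c=M$ is relatively closed. By Baire's theorem, a single constant works for all $c$ in some ball.

The vector $N_c(0)$ is the normalization of the vector dual to $d\phi(0)+c$. Hence the map $(x,c,\sigma)\mapsto\sigma N_c(x)\in T\cM$ is a submersion at each point $(0,c,1)$. It follows that $|\LC_v^kR|\leq M^{k+1}k!$, for some $M$ and all $v$ in an open subset of $T\cM$ that meets $T_0\cM$. By Lemma \ref{lem:geod}, $g$ is analytic at $0$. This contradicts $0\in K$.\qed

\subsection{Proof of Corollary \ref{cor}}
If the set in (i) were nonempty, $\psi$ would attain its maximum over $K$ at some point. This contradicts Theorem \ref{thm:main} or Theorem \ref{thm:einstein}.

For (ii), let $x_0\in S$, and let $f_1,\dots,f_l$ be $C^2$ defining functions for $S$ near $x_0$. Put $\psi:=f_1+L\sum_jf_j^2$. Then $\psi=0$ on $K$ near $x_0$, and $d\psi(x_0)\neq0$. At $x_0$,
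\[
H_p^2\psi=H_p^2f_1+2L\sum_j(H_pf_j)^2.
\]
By hypothesis, the last sum is positive on the compact set $\{|\xi|=1,\ p(x_0,\xi)=0\}$. So $\psi$ is pseudoconvex at $x_0$ for large $L$, and $x_0\notin K$.\qed

\section{Appendix}\label{sect:app}

\subsection{Reduction to a noncharacteristic hypersurface}

\begin{lem}\label{lem:touch}
Let $p=g^{ij}(x)\xi_i\xi_j$ have smooth coefficients, and let $\psi$ be pseudoconvex at $x_0$. Let $K$ be a closed set with $x_0\in K\subset\{\psi\leq\psi(x_0)\}$. Then \eqref{touch} holds for some quadratic polynomial $\phi$, after the origin is moved to a suitable point of $K$.
\end{lem}

\begin{proof}
Assume that $x_0=0$ and $\psi(0)=0$. Let $\phi_0$ be the second order Taylor polynomial of $\psi$, minus $2\delta|x|^2$. For small $\delta$, $\phi_0$ is pseudoconvex at $0$, and $\phi_0\leq-\delta|x|^2$ on $K\cap\overline B$ for a small ball $B$ centered at $0$. Put
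\[
q(x):=p(x,d\phi_0(x)),\qquad Y^i:=g^{ij}\bdy_j\phi_0,\qquad\nu:=\bdy_xq(0).
\]
If $q(0)\neq0$, we are done. Suppose that $q(0)=0$. Then $p=H_p\phi_0=0$ at $(0,d\phi_0(0))$, and at this point
\[
H_p^2\phi_0=2Y^k\big(\bdy_kg^{ij}\,\bdy_i\phi_0\,\bdy_j\phi_0+2g^{ij}\,\bdy_i\phi_0\,\bdy_j\bdy_k\phi_0\big)=2Y(0)\cdot\nu.
\]
Hence $Y(0)\cdot\nu>0$.

For small $\sigma>0$, let $x_\sigma$ maximize $\phi_\sigma:=\phi_0+\sigma\nu\cdot x$ over $K\cap\overline B$. The maximum is nonnegative, so $\delta|x_\sigma|^2\leq\sigma\nu\cdot x_\sigma$. Thus $x_\sigma=O(\sigma)$ and $\nu\cdot x_\sigma\geq0$. It follows that
\[
p(x_\sigma,d\phi_\sigma(x_\sigma))=\nu\cdot x_\sigma+2\sigma Y(0)\cdot\nu+O(\sigma^2)>0.
\]
For small $\sigma$ and $\delta'$, the polynomial $\phi:=\phi_\sigma-\phi_\sigma(x_\sigma)-\delta'|x-x_\sigma|^2$ has the required properties at $x_\sigma$.
\end{proof}

\subsection{Analyticity from an open set of directions}
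The next three lemmas adapt the classical argument for functions that are analytic along lines (cf. \cite{bs}).

\begin{lem}\label{lem:poly}
Let $\Gamma\subset\{a\in\R^n:|a|\leq r'\}$ be a ball of radius $r$. For each $k\geq0$, let $\pi_k$ be a homogeneous polynomial of degree $k$ with $|\pi_k|\leq M^{k+1}$ on $\Gamma$. Then $\sum\pi_k$ converges to an analytic function on a ball about $0$ whose radius depends only on $n,r,r',M$.
\end{lem}

\begin{proof}
By Bernstein's inequality, a polynomial $\pi$ of one variable and degree at most $k$ satisfies $|\pi(z)|\leq(2|z|+1)^k\max_{[-1,1]}|\pi|$ for all $z\in\mathbb C$. Apply this in each variable on a cube inside $\Gamma$. We get $|\pi_k|\leq C^kM^{k+1}$ on the unit ball of $\mathbb C^n$, with $C=C(n,r,r')$. By homogeneity, the series converges locally uniformly for complex $a$ with $|a|<1/(CM)$.
\end{proof}

\begin{lem}\label{lem:fields}
Let $Y_a$, $a\in\R^n$, be smooth vector fields on a ball $B_0$ centered at $0$. Suppose that they depend linearly on $a$, and that $a\mapsto Y_a(0)$ is invertible. Let $v$ be smooth. Suppose that for each $a$ in a nonempty open set there is $C_a$ with $|Y_a^k(x,v)|\leq C_a^{k+1}k!$ on $B_0$ for all $k$. Then $v$ is analytic near $0$.
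\end{lem}

\begin{proof}
By Baire's theorem, we can take $C_a=M$ for all $a$ in an open ball $\Gamma$, with center $a^*$. For small $\delta>0$, set
\[
z:=\exp(-\delta Y_{a^*})(0),\qquad G(a):=(x,v)\big(\exp(Y_a)z\big),\qquad\pi_k(a):=\frac1{k!}Y_a^k(x,v)(z).
\]
By Lemma \ref{lem:poly}, $\sum\pi_k$ is analytic on a ball that does not depend on $\delta$. For $a\in\Gamma$ and $0\leq\sigma\leq\delta$, the $k$-th derivative of $\sigma\mapsto G(\sigma a)$ is bounded by $M^{k+1}k!$. It equals $k!\,\pi_k(a)$ at $\sigma=0$. So for small $\delta$, Taylor's theorem gives $G=\sum\pi_k$ on the open set $\delta\Gamma$, and $G$ is analytic there.

The first $n$ components of $G$ form the map $a\mapsto\exp(Y_a)z$. This map sends $\delta a^*$ to $0$, and its differential there is invertible when $\delta$ is small. Its local inverse is analytic, and hence so is $v$.
\end{proof}

\begin{lem}\label{lem:geod}
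Let $g$ be a smooth pseudo-Riemannian metric near $0$. Suppose that $|\LC_v^kR|\leq M^{k+1}k!$ for all $k$ and all $v$ in an open set $\cO\subset T\cM$ that meets $T_0\cM$. Then $g$ is analytic at $0$.
\end{lem}

\begin{proof}
Let $\gamma$ be a geodesic with $\gamma(0)=0$ and $\dot\gamma(0)\in\cO$. Put $z:=\gamma(-\delta)$ and $v^*:=\dot\gamma(-\delta)$. For small $\delta$, there is an open ball $\Gamma\subset T_z\cM$, centered at $v^*$ and of radius independent of $\delta$, such that geodesics with initial velocity in $\Gamma$ have velocity in $\cO$ during the time interval $[0,\delta]$.

For small $v\in T_z\cM$, let $\cR(v)$ be the curvature tensor at $\exp_zv$, transported to $z$ along the radial geodesic. The $k$-th derivative of $\sigma\mapsto\cR(\sigma v)$ is the parallel transport of $\LC^k_{v(\sigma)}R$, where $v(\sigma)$ is the velocity of that geodesic. Let $\pi_k(v):=\LC_v^kR/k!$. By Lemma \ref{lem:poly}, $\widetilde\cR:=\sum\pi_k$ is analytic on a ball that does not depend on $\delta$. For small $\delta$, Taylor's theorem gives $\cR(\sigma v)=\widetilde\cR(\sigma v)$ for $v\in\Gamma$ and $0\leq\sigma\leq\delta$.

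Now let $v\in\delta\Gamma$ and $w\in T_z\cM$. By the Jacobi equation, $(\exp_z^*g)_v(w,w)=g_z(j(1),j(1))$, where
\[
j''(\sigma)+\widetilde\cR(\sigma v)(j(\sigma),v)\,v=0,\qquad j(0)=0,\qquad j'(0)=w.
\]
The coefficients of this linear equation are analytic in $(\sigma,v)$. Therefore $\exp_z^*g$ is analytic on $\delta\Gamma$. Since $\exp_z$ is a local diffeomorphism at $\delta v^*$ and sends this point to $0$, the lemma follows.
\end{proof}

\subsection{The role of strict convexity}\label{sect:example}
Solutions that are singular on a single ray are classical. We recall an explicit one, of Bateman's type \cite{bateman}. Let $n\geq3$, and write $x=(t,x_1,x')$ with $x'\in\R^{n-2}$. Set $w:=x_1+t-i$ and
\[
u:=\operatorname{Re}\Big[w^{-(n-2)/2}\,\Upsilon\Big(x_1-t+\frac{|x'|^2}{w}\Big)\Big],\qquad\Upsilon(\zeta):=\exp\big(-(-i\zeta)^{-1/2}\big).
\]
The argument of $\Upsilon$ lies in the closed upper half plane, and it vanishes exactly on the null line $\{x_1=t,\ x'=0\}$. On that half plane, $\Upsilon$ is smooth, flat at $0$, and holomorphic near every other point. Direct differentiation shows that $\Box u=0$. The function $u$ is analytic off the line, flat on it, and not identically zero. So its singular set is exactly the line.

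By Poincar\'e invariance, any null line can be obtained in this way. The conclusion of Theorem \ref{thm:main} therefore fails for $\Box$ at every timelike hyperplane, where $H_p^2\psi=0$. It also fails whenever $H_p^2\psi<0$ at some covector with $p=H_p\psi=0$.

\begin{thebibliography}{99}

\bibitem{alexakis} S. Alexakis, \emph{Unique continuation for the vacuum Einstein equations}, arXiv:0902.1131.

\bibitem{am1} S. Alinhac and G. M\'etivier, \emph{Propagation de l'analyticit\'e des solutions de syst\`emes hyperboliques non-lin\'eaires}, Invent. Math. \textbf{75} (1984), 189--204.

\bibitem{am2} S. Alinhac and G. M\'etivier, \emph{Propagation de l'analyticit\'e des solutions d'\'equations non-lin\'eaires de type principal}, Comm. Partial Differential Equations \textbf{9} (1984), 523--537.

\bibitem{bateman} H. Bateman, \emph{The Mathematical Analysis of Electrical and Optical Wave-Motion}, Cambridge University Press, 1915.

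\bibitem{bs} J. Bochnak and J. Siciak, \emph{Analytic functions in topological vector spaces}, Studia Math. \textbf{39} (1971), 77--112.

\bibitem{bony} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 209--246.

\bibitem{dk} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.

\bibitem{finsler} P. Finsler, \emph{\"Uber das Vorkommen definiter und semidefiniter Formen in Scharen quadratischer Formen}, Comment. Math. Helv. \textbf{9} (1936/37), 188--192.

\bibitem{ft} C. Foias and R. Temam, \emph{Gevrey class regularity for the solutions of the Navier--Stokes equations}, J. Funct. Anal. \textbf{87} (1989), 359--369.

\bibitem{gerard} P. G\'erard, \emph{Solutions conormales analytiques d'\'equations hyperboliques non lin\'eaires}, Comm. Partial Differential Equations \textbf{13} (1988), 345--375.

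\bibitem{godin} P. Godin, \emph{Propagation of analytic regularity for analytic fully nonlinear second order strictly hyperbolic equations in two variables}, Comm. Partial Differential Equations \textbf{11} (1986), 353--366.

\bibitem{gt} Y. Guo and E. S. Titi, \emph{Persistency of analyticity for nonlinear wave equations: an energy-like approach}, arXiv:1301.0137.

\bibitem{ht} N. Hanges and F. Treves, \emph{On the analyticity of solutions of first-order nonlinear PDE}, Trans. Amer. Math. Soc. \textbf{331} (1992), 627--638.

\bibitem{hor71} L. H\"ormander, \emph{Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients}, Comm. Pure Appl. Math. \textbf{24} (1971), 671--704.

\bibitem{hor85} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem{ik} A. D. Ionescu and S. Klainerman, \emph{On the local extension of Killing vector-fields in Ricci flat manifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 563--593.

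\bibitem{kato} K. Kato, \emph{New idea for proof of analyticity of solutions to analytic nonlinear elliptic equations}, SUT J. Math. \textbf{32} (1996), 157--161.

\bibitem{kv} I. Kukavica and V. Vicol, \emph{The domain of analyticity of solutions to the three-dimensional Euler equations in a half space}, Discrete Contin. Dyn. Syst. \textbf{29} (2011), 285--303.

\bibitem{kn} S. Kuksin and N. Nadirashvili, \emph{Analyticity of solutions for quasilinear wave equations and other quasilinear systems}, arXiv:1205.5926.

\bibitem{ll1} C. Laurent and C. Loyola, \emph{Global propagation of analyticity and unique continuation for semilinear waves}, arXiv:2407.02866.

\bibitem{ll2} C. Laurent and C. Loyola, \emph{Global propagation of analyticity and unique continuation for semilinear conservative PDEs}, arXiv:2602.11240.

\bibitem{morawetz} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968), 291--296.

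\bibitem{morrey} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{mzh} H. M\"uller zum Hagen, \emph{On the analyticity of stationary vacuum solutions of Einstein's equation}, Proc. Cambridge Philos. Soc. \textbf{68} (1970), 199--201.

\bibitem{skk} M. Sato, T. Kawai and M. Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lecture Notes in Math. 287, Springer, 1973, 265--529.

\end{thebibliography}

\end{document}
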